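\documentclass[11pt]{article}

\title{Convexity of Loewner energy via holomorphic motions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\usepackage[margin=1.3in]{geometry}
\usepackage{amsthm,amsmath,amsfonts,amssymb}
\usepackage{enumitem,cite,url}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Chat}{\hat{\mathbb{C}}}
\newcommand{\ud}{\mathbb{D}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\ep}{\varepsilon}
\newcommand{\id}{\mathrm{id}}
\newcommand{\gmin}{\gamma^{\mathrm{min}}}
\renewcommand{\Re}{\mathrm{Re}\,}
\renewcommand{\Im}{\mathrm{Im}\,}

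\begin{document}
\maketitle

\begin{abstract}
We prove that Loewner energy is a convex function of the curve. If two finite-energy curves do not cross, then the energy is convex along the level lines of harmonic measure between them. In general, two finite-energy curves in the same isotopy class, relative to arbitrary closed sets of obstacles and of at least three pinned points, are joined within this class by a path along which the energy is strongly convex with a universal constant. Each such class therefore has a unique minimizer and no other local minimizer of finite energy, and almost minimizers are quasiconformally close to the minimizer. The key step is an exact Jensen formula for Loewner energy, valid for every holomorphic motion of a quasicircle.
\end{abstract}

\section{Introduction}

Friz and Shekhar \cite{FS} and Wang \cite{W1} attached to a chord $\gamma$ between prime ends $a,b$ of a simply connected domain $D$ its \textit{Loewner energy} $I_{D;a,b}(\gamma)=\frac12\int_0^\infty\dot\lambda_t^2\,dt$, where $\lambda$ is the driving function of $\gamma$. This is the large deviation rate function of $\mathrm{SLE}_\kappa$ as $\kappa\to0$. Rohde and Wang \cite{RW} extended it to a M\"obius invariant energy $I(\gamma)\in[0,\infty]$ of Jordan curves in $\Chat$, which contains the chordal one through the identity
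\begin{equation}\label{eq:chord-loop}
 I_{\C\setminus[0,\infty);0,\infty}(\gamma)=I(\gamma\cup[0,\infty]).
\end{equation}
Wang \cite{W2} then identified $I$ with the universal Liouville action of Takhtajan and Teo \cite{TT06}, up to a constant factor.

Many problems about this energy ask to minimize it under a topological constraint, such as passing through given points in a given isotopy class \cite{W1,RW,BJRW,Sung}. The energy is a quadratic form in $\lambda$, but this is of little help, because the constraints depend on $\lambda$ in a highly nonlinear way. In this article we find a way to interpolate between curves that respects such constraints and makes the energy convex. The simplest case is an analogue of Hadamard's three circles theorem.

\begin{thm}\label{thm:nested}
Let $\Omega_0\subset\Omega_1$ be Jordan domains whose boundaries $\gamma_0,\gamma_1$ have finite energy. Let $u$ be the bounded harmonic function on $\Omega_1\setminus\overline{\Omega_0}$ with boundary values $0$ on $\gamma_0\setminus\gamma_1$ and $1$ on $\gamma_1\setminus\gamma_0$. For $0<t<1$, let $\gamma_t=\{u=t\}\cup(\gamma_0\cap\gamma_1)$. Then $t\mapsto I(\gamma_t)$ is continuous and convex on $[0,1]$.
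\end{thm}

By \eqref{eq:chord-loop}, this also covers two chords that do not cross. For crossing curves, level sets of harmonic measure need not be Jordan curves, and we need a more flexible notion. Recall that a \textit{holomorphic motion} of a set $Y\subset\Chat$ over a domain is a family of injections $h_\tau:Y\to\Chat$, indexed by the points $\tau$ of the domain, such that each $\tau\mapsto h_\tau(z)$ is holomorphic and $h_\tau=\id$ at some base point.

\begin{df}
A family of Jordan curves $(\gamma_t)_{a<t<b}$ is a \textit{harmonic path relative to $E\subset\Chat$} if there is a holomorphic motion $(h_\tau)$ of $\Chat$ over the strip $\{a<\Re\tau<b\}$, based at some $t_0\in(a,b)$, such that every $h_\tau$ fixes $E$ pointwise and $h_\tau(\gamma_{t_0})=\gamma_{\Re\tau}$.
\end{df}

Thus imaginary time only reparameterizes the curve. The model example is the family of circles $\{|z|=e^t\}$, with $h_\tau(z)=e^\tau z$.

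We next describe the constraints. Write $\gamma^n\to\gamma$ if $\gamma^n=\Theta_n(\gamma)$ for homeomorphisms $\Theta_n$ of $\Chat$ converging uniformly to the identity. Two curves are \textit{isotopic relative to $F$} if an isotopy of $\Chat$ that fixes $F$ pointwise carries one to the other. Fix a Jordan curve $\Gamma$. For finite $F$, let $\X(F,\Gamma)$ be the closure of the isotopy class of $\Gamma$ relative to $F$ in the space of Jordan curves. For closed $E\subset\Chat$, let
\[
 \X(E,\Gamma):=\bigcap_{F\subset E\text{ finite}}\X(F,\Gamma),\qquad P:=E\cap\Gamma .
\]
The curves in $\X(E,\Gamma)$ are pinned at the points of $P$. The set $E\setminus\Gamma$ is an obstacle, which they may touch but not cross. If $E$ is a finite subset of $\Gamma$, then $\X(E,\Gamma)$ is the usual isotopy class. We measure distances by
\[
 d_P(\gamma,\eta):=\inf\big\{\|\mu_\Phi\|_\infty:\ \Phi:\Chat\to\Chat\text{ quasiconformal},\ \Phi|_P=\id,\ \Phi(\gamma)=\eta\big\},
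\]
where $\mu_\Phi$ is the Beltrami coefficient and $\inf\varnothing:=1$. Our main result is the following.

\begin{thm}[Convexity]\label{thm:main}
Suppose $P=E\cap\Gamma$ has at least three points and $\gamma_0,\gamma_1\in\X(E,\Gamma)$ have finite energy. Then there is a harmonic path $(\gamma_t)_{0<t<1}$ relative to $E$, contained in $\X(E,\Gamma)$, such that $t\mapsto\gamma_t$ is $d_P$-continuous on $[0,1]$, the function $t\mapsto I(\gamma_t)$ is continuous and convex on $[0,1]$, and
\begin{equation}\label{eq:main}
 I(\gamma_t)\le(1-t)I(\gamma_0)+tI(\gamma_1)-\tfrac43\,t(1-t)\,d_P(\gamma_0,\gamma_1)^2 .
\end{equation}
\end{thm}

The constant does not depend on the constraint or on the energies of the curves. We also show that $e^{I(\gamma_t)/12}$ is the Laplace transform of a positive measure (Proposition~\ref{prop:three-lines}).

\begin{cor}\label{cor:unique}
Suppose $P=E\cap\Gamma$ has at least three points and $\X(E,\Gamma)$ contains a finite-energy curve. Then $I$ has a unique minimizer $\gmin$ in $\X(E,\Gamma)$, it has no other local minimizer of finite energy with respect to $d_P$, and
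\begin{equation}\label{eq:stability}
 I(\gamma)-I(\gmin)\ge\tfrac43\,d_P(\gamma,\gmin)^2\qquad\text{for all }\gamma\in\X(E,\Gamma).
\end{equation}
In particular, each isotopy class of chords in $(D;a,b)$ through a finite set $\underline z\subset D$ has a unique minimizer of $I_{D;a,b}$. Any chord in the class whose energy exceeds the minimum by $\ep<4/3$ is the image of the minimizer under a quasiconformal self-map of $D$ that fixes $\underline z$ and all prime ends and has $\|\mu\|_\infty\le\sqrt{3\ep}/2$.
\end{cor}

These results rest on an identity for arbitrary holomorphic motions. Given a quasicircle $\gamma$, let $f$ and $g$ map $\ud$ and $\ud^*=\Chat\setminus\overline\ud$ conformally onto its two sides. Every quasisymmetric homeomorphism $\varphi$ of $S^1$ equals $f^{-1}\circ g$ for some $\gamma$, unique up to M\"obius maps, and we write $J(\varphi):=I(\gamma)$. Now let $(h_\zeta)_{\zeta\in\ud}$ be a holomorphic motion of $\Chat$ based at $0$. Let $f_\zeta$ and $g_\zeta$ be conformal maps from $\ud$ and $\ud^*$ onto the corresponding sides of $\gamma^\zeta:=h_\zeta(\gamma)$. Seen from the two sides, the motion induces the circle homeomorphisms
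\[
 \varphi_\zeta^+:=f_\zeta^{-1}\circ h_\zeta\circ f_0,\qquad \varphi_\zeta^-:=g_\zeta^{-1}\circ h_\zeta\circ g_0 .
\]
We denote the mean over the circle $|\zeta|=r$ by $\langle\,\cdot\,\rangle_r$.

\begin{thm}[Jensen formula]\label{thm:jensen}
For every quasicircle $\gamma$ and every such motion, $\zeta\mapsto I(\gamma^\zeta)$ is an increasing limit of continuous subharmonic functions. For $0<r<1$, we have the identity in $[0,\infty]$
\begin{equation}\label{eq:jensen}
 \big\langle I(\gamma^\zeta)\big\rangle_r=I(\gamma)+\big\langle J(\varphi^+_\zeta)+J(\varphi^-_\zeta)\big\rangle_r .
\end{equation}
\end{thm}

Let us compare these statements with earlier work. When $E$ is a finite subset of $\Gamma$, the uniqueness in Corollary~\ref{cor:unique} is a theorem of Bonk, Junnila, Rohde, and Wang \cite{BJRW}. They show by potential theory that each class contains one $C^1$ piecewise geodesic curve, an argument in which the energy itself plays no role. Sung \cite{Sung} proved that chordal minimizers exist and are piecewise geodesic, in the course of his proof of reversibility, and conjectured that they are unique. Corollary~\ref{cor:unique} confirms this. We do not address the other half of his conjecture, that every $C^1$ piecewise geodesic chord is a minimizer. The closest predecessor of Theorem~\ref{thm:nested} that we know of is the monotonicity of energy along the equipotentials of a single curve, due to Viklund and Wang \cite{VW}.

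Takhtajan and Teo showed that the Liouville action is a K\"ahler potential on quasi-Fuchsian space \cite{TT03} and on the Weil--Petersson Teichm\"uller space \cite{TT06}. Formula \eqref{eq:jensen} is an integrated, two-sided form of this fact. For smooth families it is close to the cocycle identities of Alekseev, Shatashvili, and Takhtajan \cite{AST}; see also \cite{MP}. What matters for us is that Theorem~\ref{thm:jensen} assumes no regularity and no finiteness. The curves that we construct are not known in advance to have finite energy.

\subsection{Proof overview}

Holomorphic functions of finite Dirichlet integral on the two sides of $\gamma$ are paired by $\oint_\gamma v\,du$, and $I(\gamma)$ is $24$ times the logarithm of the absolute determinant of this pairing. Under a holomorphic motion the pairing stays fixed, while both function spaces move holomorphically. Looking at finite minors gives Theorem~\ref{thm:jensen}. A subharmonic function of $\Re\tau$ is convex, so the energy is convex along harmonic paths. The last term in \eqref{eq:jensen} makes this quantitative.

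It remains to join two given curves by a harmonic path. If they are analytic, we add their intersection points to the set of pinned points for as long as the curves remain isotopic. When this is no longer possible, corresponding arcs bound lenses in the universal cover of the punctured sphere. The projected lenses may overlap, but a maximum principle shows that their level lines at a common height never meet. These level lines form the path. General curves and constraints are reached by approximation.

\begin{remark}
The following heuristic guided the proof. The complexified reparameterization group acts on parameterized curves, so unparameterized curves formally make up a symmetric space $G^\C/G$. Its geodesics are the harmonic paths, and $I$ is a Kempf--Ness functional. The same picture for K\"ahler metrics \cite{Don} leads to the convexity of the K-energy and the uniqueness of its minimizers \cite{BB}. Harmonic paths are also translation invariant versions of the Levi-flat hypersurfaces studied in \cite{For,Slo89}. We use none of these results.
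\end{remark}

Section~\ref{sec:prelim} collects facts about holomorphic motions, the determinant formula for the energy, and isotopy classes. Theorems~\ref{thm:jensen} and~\ref{thm:nested} are proved in Section~\ref{sec:convex}. In Section~\ref{sec:isotopy} we construct harmonic paths and prove Theorem~\ref{thm:main} and Corollary~\ref{cor:unique}.

\section{Preliminaries}\label{sec:prelim}

We use the extended $\lambda$-lemma in the following form \cite{BR,Slo91}.

\begin{thmx}\label{thm:lambda}
A holomorphic motion over $\ud$ of any subset of $\Chat$, based at $0$, extends to a holomorphic motion of $\Chat$. For a holomorphic motion $(h_\zeta)$ of $\Chat$ over $\ud$ based at $0$, each $h_\zeta$ is quasiconformal, and $\zeta\mapsto\mu_{h_\zeta}\in L^\infty$ is holomorphic with $\|\mu_{h_\zeta}\|_\infty\le|\zeta|$.
\end{thmx}

Up to a conformal change of parameter, this applies to motions over a strip. The base point of a motion of $\Chat$ can be moved to any $\tau_0$ by passing to $h_\tau\circ h_{\tau_0}^{-1}$.

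\subsection{Loewner energy as a determinant}\label{sec:det}

Let $T$ be a positive invertible operator on a separable Hilbert space with $T\ge1$ (resp.\ $T\le1$). For a finite-dimensional subspace $U$, let $\det_UT$ be the determinant of the compression of $T$ to $U$. Taking Schur complements shows that it increases (resp.\ decreases) with $U$. Along any increasing sequence of subspaces with dense union, it converges to the Fredholm determinant if $T-1$ is of trace class, and to $\infty$ (resp.\ $0$) otherwise. We denote the limit by $\det T$.

If $\gamma$ is bounded and $g(\infty)=\infty$, the \textit{Grunsky matrix} $B=(\sqrt{nk}\,b_{nk})_{n,k\ge1}$ is defined by
\[
 \log\frac{g(z)-g(w)}{z-w}=\mathrm{const}-\sum_{n,k\ge1}b_{nk}z^{-n}w^{-k}.
\]
The next statement combines results of \cite{RW}, \cite{W2}, and \cite[Ch.~2]{TT06}; see also \cite{FVW}.

\begin{thmx}\label{thm:det}
A Jordan curve with $I(\gamma)\le c<\infty$ is the image of $S^1$ under a $K(c)$-quasiconformal map of $\Chat$. For every bounded quasicircle, $\|B\|<1$ and $I(\gamma)=-12\log\det(1-B^*B)\in[0,\infty]$.
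\end{thmx}

Let $H$ be the space of Fourier series $u=\sum u_ne^{in\theta}$, modulo constants, with $\|u\|^2=\sum|n||u_n|^2<\infty$. Let $H_+$ and $H_-$ be the subspaces of positive and negative modes. Put
\[
 \omega(u,v)=\sum_n n\,u_nv_{-n},\qquad [u,v]=\omega(u,\bar v).
\]
Then $\omega$ vanishes on $H_+\times H_+$ and on $H_-\times H_-$, and $[u,u]=\pm\|u\|^2$ on $H_\pm$. The following is due to Nag and Sullivan \cite{NS}.

\begin{thmx}\label{thm:NS}
Composition with a quasisymmetric homeomorphism $\varphi$ of $S^1$ is a bounded invertible operator on $H$ that preserves $\omega$ and complex conjugation. The space $H_+\circ\varphi$ is the graph of an operator $Z_\varphi:H_+\to H_-$ with $\|Z_\varphi\|<1$. This operator depends holomorphically on the Beltrami coefficient $\mu\in L^\infty(\ud)$ of a quasiconformal extension of $\varphi$.
\end{thmx}

The last assertion can be seen from an explicit formula. If $\mathcal C$ and $\mathcal S$ are the Cauchy and Beurling transforms and $x\in H_+$, then $x+\mathcal C(1-\mu\mathcal S)^{-1}(\mu x')$ solves the Beltrami equation in $\ud$, and the trace of its second term is $Z_\varphi x$.

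\begin{lem}\label{lem:J}
For quasisymmetric $\varphi$, we have $J(\varphi)=-12\log\det(1-Z_\varphi^*Z_\varphi)$. If $J(\varphi)<4/3$, then $\varphi$ extends quasiconformally to $\ud$, and to $\ud^*$, with $\|\mu\|_\infty^2\le\frac34J(\varphi)$.
\end{lem}

\begin{proof}
Write $\varphi=f^{-1}\circ g$ with $g(\infty)=\infty$. The $n$th Faber polynomial $q_n$ of $g$ satisfies $q_n\circ g=z^n+n\sum_kb_{nk}z^{-k}$. Since $q_n\circ f\in H_+$ and $q_n\circ g=(q_n\circ f)\circ\varphi$, the matrix of $Z_\varphi$ in the bases $(z^{\pm n}/\sqrt n)$ is $B$. Theorem~\ref{thm:det} gives the formula, and in particular $J(\varphi)\ge12\|B\|^2$.

The Schwarzian derivative of $g$ is $S_g(z)=-6\sum nk\,b_{nk}z^{-n-k-2}$, so $(|z|^2-1)^2|S_g(z)|\le6\|B\|$. If $3\|B\|<1$, the Ahlfors--Weill theorem \cite{AW} extends $g$ quasiconformally to $\ud$ with $\|\mu\|_\infty\le3\|B\|$. Composing with $f^{-1}$ gives the extension of $\varphi$ to $\ud$, and reflection gives the one to $\ud^*$.
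\end{proof}

Let $\gamma$ be a quasicircle. By Theorem~\ref{thm:NS}, the maps $f$ and $g$ transplant $H$, with its conjugation and the form $\omega$, to one and the same space $H(\gamma)$. Define
\[
 W^+:=H_+\circ f^{-1},\qquad W^-:=H_-\circ g^{-1}.
\]
These are Hilbert spaces with inner products $[\cdot,\cdot]$ and $-[\cdot,\cdot]$. We have $H(\gamma)=\overline{W^-}\oplus W^-$, where the bar denotes conjugation. Let $A:W^+\to\overline{W^-}$ be the projection along $W^-$, so that
\begin{equation}\label{eq:pairing}
 \omega(u,v)=[Au,\bar v]\qquad(u\in W^+,\ v\in W^-).
\end{equation}
In the coordinate $g$, the space $W^+$ consists of the vectors $u=x+Zx$, where $x\in H_+$ and $Z=Z_{f^{-1}\circ g}$. Here $Au=x$ and $[u,u]=\|x\|^2-\|Zx\|^2$. Hence $A$ is invertible and $A^*A$ is unitarily equivalent to $(1-Z^*Z)^{-1}\ge1$. We obtain
\begin{equation}\label{eq:detA}
 I(\gamma)=12\log\det(A^*A),
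\end{equation}
a coordinate-free version of a formula in \cite{FVW}.

\subsection{Compactness and approximation}

\begin{lem}\label{lem:compact}
The energy $I$ is lower semicontinuous. A sequence of Jordan curves with bounded energies and spherical diameters bounded below has a convergent subsequence.
\end{lem}

\begin{proof}
This is well known (cf.\ \cite{RW}). By Theorem~\ref{thm:det}, the curves are $\Psi_n(S^1)$ for uniformly quasiconformal maps $\Psi_n$. We can normalize these to send three fixed points of $S^1$ to well separated points, and then a subsequence converges uniformly to a quasiconformal map. When curves converge, so do their Grunsky coefficients, by the kernel theorem. Finally, $I$ is the supremum of the quantities $-12\log\det(1-B_N^*B_N)$, where $B_N$ is the upper left $N\times N$ corner of $B$.
\end{proof}

We will identify limits using the fact that a Jordan curve contained in another Jordan curve is equal to it.

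The function $d_P$ is symmetric and satisfies the triangle inequality. Suppose $P$ has at least three points. By compactness of normalized quasiconformal maps, the infimum defining $d_P$ is attained when it is less than $1$, and $d_P(\gamma^n,\gamma)\to0$ implies $\gamma^n\to\gamma$. For the same reason, if $P_n$ increases to a dense subset of $P$, $\gamma^n\to\gamma$, and $\eta^n\to\eta$, then
\begin{equation}\label{eq:d-lsc}
 d_P(\gamma,\eta)\le\liminf_{n\to\infty}d_{P_n}(\gamma^n,\eta^n).
\end{equation}

We also use a standard fact from surface topology (see \cite{Ham} and \cite[Ch.~1--2]{FM}).
\begin{itemize}
\item[($*$)] A homeomorphism of $\Chat$ that fixes a finite set $F$ pointwise and is sufficiently close to the identity is isotopic to the identity relative to $F$. The same holds for homeomorphisms of $\overline\ud$ relative to $F\cup\partial\ud$.
\end{itemize}

\begin{lem}\label{lem:countable}
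Let $F_1\subset F_2\subset\cdots$ be finite subsets of $E$ such that $\bigcup F_n$ is dense in $E$ and $\bigcup F_n\cap\Gamma$ is dense in $P$. Then $\X(E,\Gamma)=\bigcap_n\X(F_n,\Gamma)$.
\end{lem}

\begin{proof}
Let $\gamma$ belong to the right-hand side and let $F\subset E$ be finite. For large $n$, there are homeomorphisms $\Theta_n\to\id$ with $\Theta_n(\Gamma)=\Gamma$ and $\Theta_n(F)\subset F_n$: slide the points of $F\cap\Gamma$ along $\Gamma$, and move the other points within small disks disjoint from $\Gamma$. Since $\gamma\in\X(\Theta_n(F),\Gamma)$, we have $\Theta_n^{-1}(\gamma)\in\X(F,\Gamma)$. This set is closed, so it contains $\gamma$.
\end{proof}

\begin{lem}\label{lem:approx}
Let $\gamma$ be a Jordan curve of finite energy.
\begin{enumerate}[label=(\roman*)]
\item Suppose $f(\ud)$ is bounded, $r_n\uparrow1$, and $Q_n$ are polynomials converging locally uniformly to the identity. Then $Q_n(f(r_nS^1))$ is an analytic Jordan curve for large $n$, and its energy tends to $I(\gamma)$.
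\item If $F$ is finite and $\gamma\in\X(F,\Gamma)$, then there are analytic Jordan curves $\gamma^n\to\gamma$, isotopic to $\Gamma$ relative to $F$, with $I(\gamma^n)\to I(\gamma)$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) For large $n$, the map $Q_n$ is injective on a fixed disk containing $\gamma$. By M\"obius invariance, Theorem~\ref{thm:det} also holds with the Grunsky matrix of $f$. The entries of this matrix are, up to a constant factor, the coefficients of
\[
 L_f(z,w):=\partial_z\partial_w\log\frac{f(z)-f(w)}{z-w}
\]
with respect to the orthonormal monomials in $L^2(\ud\times\ud)$. In particular, $L_f\in L^2$. With $f_n(z)=f(r_nz)$, we have
\[
 L_{Q_n\circ f_n}(z,w)=r_n^2L_f(r_nz,r_nw)+L_{Q_n}(f_n(z),f_n(w))\,f_n'(z)f_n'(w).
\]
The first term tends to $L_f$ in $L^2$. The second tends to $0$ in $L^2$, because $L_{Q_n}\to0$ locally uniformly and $f(\ud)$ is bounded. So the Grunsky matrices converge in Hilbert--Schmidt norm, and the energies converge.

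(ii) We may assume that $f(\ud)\cup F$ is bounded. Choose $\Theta_n\to\id$ with $\Theta_n(\gamma)$ isotopic to $\Gamma$ relative to $F$. Extend $f$ to a homeomorphism of $\Chat$ and put $\Lambda_n(z)=f(r_nf^{-1}(z))$, so that $\Lambda_n\to\id$. Lagrange interpolation gives polynomials $Q_n\to\id$ of bounded degree such that $Q_n\circ\Lambda_n\circ\Theta_n^{-1}$ fixes $F$ pointwise. Cutting off $Q_n-\id$ outside a large disk turns $Q_n$ into a homeomorphism of $\Chat$ that tends uniformly to the identity. Then $\gamma^n:=Q_n(\Lambda_n(\gamma))$ converges to $\gamma$, and by ($*$) it is isotopic to $\Theta_n(\gamma)$ relative to $F$ for large $n$. Now apply (i).
\end{proof}

\section{Proof of convexity along harmonic paths}\label{sec:convex}

We first prove the Jensen formula. We then apply it to motions over a strip (Proposition~\ref{prop:three-lines}) and deduce Theorem~\ref{thm:nested}.

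\subsection{The Jensen formula}

For a quasicircle $\gamma$ and $N\ge1$, define the truncated energy
\[
 I_N(\gamma):=24\log\sup\big|\det\big(\omega(u_i,v_j)\big)_{i,j\le N}\big|,
\]
where the supremum is over orthonormal $N$-tuples $(u_i)$ in $W^+$ and $(v_j)$ in $W^-$. Suppose $(u_i)$ spans $U$. By \eqref{eq:pairing}, the best choice of $(v_j)$ spans $\overline{AU}$, and the absolute value of the determinant is then $(\det_UA^*A)^{1/2}$. Hence $0\le I_N(\gamma)<\infty$, and $I_N(\gamma)\uparrow I(\gamma)$ by \eqref{eq:detA}.

\begin{proof}[Proof of Theorem~\ref{thm:jensen}]
Composition with $h_\zeta$ identifies $H(\gamma^\zeta)$ with $H(\gamma)$ and preserves $\omega$ and conjugation. Let $W^\pm_\zeta\subset H(\gamma)$ and $A_\zeta$ be the objects attached to $\gamma^\zeta$ in Section~\ref{sec:det}.

In the coordinate $f_0$, the space $W_\zeta^+$ is $H_+\circ\varphi_\zeta^+$. It is therefore the graph of an operator $Z_\zeta^+:W_0^+\to\overline{W_0^+}$, a copy of $Z_{\varphi_\zeta^+}$. The Beltrami coefficient of $f_\zeta^{-1}\circ h_\zeta\circ f_0$ is the pullback of $\mu_{h_\zeta}$ by $f_0$. By Theorems~\ref{thm:lambda} and~\ref{thm:NS}, $Z_\zeta^+$ is holomorphic in $\zeta$, with $\|Z^+_\zeta\|<1$ and $Z_0^+=0$. The same argument in $\ud^*$ shows that $W_\zeta^-$ is the graph of a holomorphic family $Z_\zeta^-:W_0^-\to\overline{W_0^-}$. In the coordinate $g_0$, this graph is $H_-\circ\varphi^-_\zeta$, the conjugate of $H_+\circ\varphi^-_\zeta$. The isomorphisms $R_\zeta^\pm:=1+Z_\zeta^\pm$ from $W_0^\pm$ to $W_\zeta^\pm$ satisfy
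\[
 T_\zeta^\pm:=(R_\zeta^\pm)^*R_\zeta^\pm=1-(Z_\zeta^\pm)^*Z_\zeta^\pm,
\]
and Lemma~\ref{lem:J} gives $J^\pm(\zeta):=J(\varphi_\zeta^\pm)=-12\log\det T_\zeta^\pm$.

\medskip\noindent\textit{Step 1: subharmonicity.}
Let $U\subset W_0^+$ and $V\subset W_0^-$ be $N$-dimensional, with orthonormal bases $(u_i)$ and $(v_j)$. The function $\Delta_{U,V}(\zeta):=\det(\omega(R_\zeta^+u_i,R_\zeta^-v_j))$ is holomorphic. In terms of Schatten norms,
\[
 J_U^+(\zeta):=-12\log{\det}_UT_\zeta^+=12\sum_{k\ge1}\frac1k\big\|Z_\zeta^+|_U\big\|_{2k}^{2k}.
\]
So $J_U^+$ is continuous, subharmonic, nonnegative, and zero at the origin. The same holds for the analogous function $J_V^-$. The Gram determinants of $(R_\zeta^+u_i)$ and $(R_\zeta^-v_j)$ are $\det_UT_\zeta^+$ and $\det_VT_\zeta^-$. Orthonormalizing these tuples yields
\begin{equation}\label{eq:IN}
 I_N(\gamma^\zeta)=\sup_{U,V}\Big(24\log|\Delta_{U,V}(\zeta)|+J_U^+(\zeta)+J_V^-(\zeta)\Big).
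\end{equation}
For fixed $N$, the exponentials of the functions in parentheses are locally Lipschitz, uniformly in $U$ and $V$. Since $I_N\ge0$, it follows that $I_N(\gamma^\zeta)$ is continuous. As a continuous supremum of subharmonic functions, it is subharmonic. This proves the first assertion.

\medskip\noindent\textit{Step 2: the inequality $\ge$ in \eqref{eq:jensen}.}
Choose increasing $N$-dimensional subspaces $U_N\subset W_0^+$ with dense union, and let $V_N=\overline{A_0U_N}$. Since $A_0$ is invertible, the $V_N$ also increase and have dense union. From \eqref{eq:IN} and the sub-mean inequality for $\log|\Delta_{U_N,V_N}|$, we get
\[
 \big\langle I(\gamma^\zeta)\big\rangle_r\ge12\log{\det}_{U_N}(A_0^*A_0)+\big\langle J^+_{U_N}+J^-_{V_N}\big\rangle_r .
\]
Now let $N\to\infty$ and use monotone convergence.

\medskip\noindent\textit{Step 3: the inequality $\le$.}
We may assume that the right-hand side of \eqref{eq:jensen} is finite. The functions $J^\pm$ are increasing limits of nonnegative continuous subharmonic functions. Hence their circle means increase with the radius, and by the Poisson inequality they are locally bounded in $|\zeta|<r$. Since $J^\pm\ge12\|Z^\pm\|_2^2$, the operators $Z_\zeta^\pm$ are holomorphic in this disk with values in the Hilbert--Schmidt class.

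Define $M_\zeta:W_0^+\to\overline{W_0^-}$ by $[M_\zeta u,\bar v]=\omega(R_\zeta^+u,R_\zeta^-v)$. By \eqref{eq:pairing},
\begin{equation}\label{eq:M}
 M_\zeta=\big(\overline{R_\zeta^-}\big)^*A_\zeta R_\zeta^+ ,
\end{equation}
so $M_\zeta$ is invertible and $M_0=A_0$. The difference $M_\zeta-A_0$ corresponds to the form
\[
 \omega(Z_\zeta^+u,v)+\omega(u,Z_\zeta^-v)+\omega(Z_\zeta^+u,Z_\zeta^-v).
\]
In the coordinate $g_0$, the restriction of $\omega$ to $W_0^+\times\overline{W_0^-}$ is $\omega(x+Zx,y)=\omega(Zx,y)$ for $x,y\in H_+$, where $Z=Z_{f_0^{-1}\circ g_0}$. This form is Hilbert--Schmidt because $I(\gamma)<\infty$. By conjugation, so is the restriction of $\omega$ to $\overline{W_0^+}\times W_0^-$. Each of the three terms thus contains two Hilbert--Schmidt factors, and $M_\zeta-A_0$ is holomorphic with values in the trace class. Therefore $\Delta(\zeta):=\det(A_0^{-1}M_\zeta)$ is holomorphic and has no zeros in $|\zeta|<r$.

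By \eqref{eq:M}, the operator $A_\zeta^*A_\zeta$ is similar to $(T_\zeta^+)^{-1}M_\zeta^*\big(\overline{T_\zeta^-}\big)^{-1}M_\zeta$. Multiplicativity of Fredholm determinants gives
\begin{equation}\label{eq:factor}
 I(\gamma^\zeta)=I(\gamma)+J^+(\zeta)+J^-(\zeta)+24\log|\Delta(\zeta)|,\qquad|\zeta|<r.
\end{equation}
The last term is harmonic and vanishes at $0$, so \eqref{eq:jensen} holds for all radii $s<r$. By Step 1, $I(\gamma^\zeta)$ is lower semicontinuous. Fatou's lemma now gives
\[
 \big\langle I(\gamma^\zeta)\big\rangle_r\le\liminf_{s\uparrow r}\big\langle I(\gamma^\zeta)\big\rangle_s\le I(\gamma)+\langle J^++J^-\rangle_r. \qedhere
\]
\end{proof}

\subsection{A three lines theorem}

\begin{prop}\label{prop:three-lines}
Let $(\gamma_t)$ be a harmonic path of quasicircles relative to a set $P$, possibly empty, that is contained in these curves.
\begin{enumerate}[label=(\roman*)]
\item The function $t\mapsto I(\gamma_t)\in[0,\infty]$ is convex.
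\item If $a<b$ are parameters of the path, $0<t<1$, and $c=(1-t)a+tb$, then
\[
 I(\gamma_c)+\tfrac43\Big((1-t)\,d_P(\gamma_c,\gamma_a)^2+t\,d_P(\gamma_c,\gamma_b)^2\Big)\le(1-t)I(\gamma_a)+tI(\gamma_b).
\]
\item On any open interval where the energy is finite, $e^{I(\gamma_t)/12}=\int_\R e^{tx}\,d\nu(x)$ for a positive measure $\nu$.
\end{enumerate}
\end{prop}

\begin{proof}
(i) The function $I_N(\gamma_{\Re\tau})$ is subharmonic and depends only on $\Re\tau$, so it is convex. Let $N\to\infty$.

(ii) We may assume that $I(\gamma_a)$ and $I(\gamma_b)$ are finite. Let $\ell$ be the affine function with these values at $a$ and $b$, so that $I(\gamma_s)\le\ell(s)$ on $[a,b]$. Let $\zeta\mapsto\tau(\zeta)$ map $\ud$ conformally onto $\{a<\Re\tau<b\}$ with $\tau(0)=c$. Apply \eqref{eq:jensen} to $\gamma_c$ and the motion $h_{\tau(\zeta)}\circ h_c^{-1}$. Since $\ell(\Re\tau(\zeta))$ is harmonic, we get
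\begin{equation}\label{eq:deficit}
 I(\gamma_c)+\langle J^++J^-\rangle_r\le\ell(c).
\end{equation}
We claim that
\begin{equation}\label{eq:d-J}
 \tfrac43\,d_P(\gamma_c,\gamma_{\Re\tau(\zeta)})^2\le J^+(\zeta)+J^-(\zeta).
\end{equation}
As $d_P\le1$, we may assume that the right-hand side is less than $4/3$. Let $\Phi^+$ and $\Phi^-$ be the extensions of $\varphi^+_\zeta$ to $\ud$ and of $\varphi^-_\zeta$ to $\ud^*$ given by Lemma~\ref{lem:J}. The maps $f_\zeta\circ\Phi^+\circ f_0^{-1}$ and $g_\zeta\circ\Phi^-\circ g_0^{-1}$ both agree with the motion on $\gamma_c$. They glue to a homeomorphism of $\Chat$ that fixes $P$ and maps $\gamma_c$ onto $\gamma_{\Re\tau(\zeta)}$. It is quasiconformal because quasicircles are removable, and the dilatation bound in Lemma~\ref{lem:J} gives \eqref{eq:d-J}.

By Theorem~\ref{thm:lambda}, $s\mapsto\gamma_s$ is $d_P$-continuous. As $r\to1$, the value $\Re\tau(re^{i\theta})$ tends to $a$ on a fraction $1-t$ of the circle and to $b$ on a fraction $t$. Insert \eqref{eq:d-J} into \eqref{eq:deficit} and use bounded convergence.

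(iii) On such an interval the energy is locally bounded, by (i). So \eqref{eq:factor} holds on the entire strip over it, with $\gamma$ the curve at the base point. We now index all objects by points of the strip. Then $e^{I(\gamma_{\Re\tau})/12}=K(\tau,\tau)$, where
\[
 K(\tau,\sigma):=\frac{e^{I(\gamma)/12}\,\Delta(\tau)\overline{\Delta(\sigma)}}{\det\big(1-(Z_\sigma^+)^*Z_\tau^+\big)\det\big(1-(Z_\sigma^-)^*Z_\tau^-\big)} .
\]
This kernel is positive semidefinite, because
\[
 \det(1-Z_\sigma^*Z_\tau)^{-1}=\sum_{k\ge0}\mathrm{tr}\big((\mathrm{Sym}^kZ_\sigma)^*\,\mathrm{Sym}^kZ_\tau\big).
\]
It is holomorphic in $(\tau,\bar\sigma)$, and hence determined by its diagonal. It follows that $K(\tau+iy,\sigma+iy)=K(\tau,\sigma)$ for real $y$, so $K$ depends only on $\tau+\bar\sigma$. Thus $K(s,t)=\exp(I(\gamma_{(s+t)/2})/12)$ for real $s$ and $t$. By the Bernstein--Widder theorem \cite[Ch.~VI, \S21]{Wid}, a continuous function $k$ on an open interval for which the kernel $k(\frac{s+t}2)$ is positive semidefinite is the two-sided Laplace transform of a positive measure.
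\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:nested}]
Suppose first that $\gamma_0$ and $\gamma_1$ are disjoint and analytic. Let $\psi$ map $\{1<|w|<e^m\}$ conformally onto the annulus between them, with the unit circle going to $\gamma_0$. It extends univalently to a slightly larger annulus. The maps $\psi(e^{m(1/2+iy)})\mapsto\psi(e^{m(\tau+iy)})$ form a holomorphic motion of $\gamma_{1/2}$. By Theorem~\ref{thm:lambda}, the level lines therefore extend to a harmonic path $(\gamma_t)_{-\ep<t<1+\ep}$, and Proposition~\ref{prop:three-lines} applies.

In general, let $C=\gamma_0\cap\gamma_1$. If $C\neq\varnothing$, each component of $\Omega_1\setminus\overline{\Omega_0}$ lies between an arc of $\gamma_0\setminus C$ and an arc of $\gamma_1\setminus C$ with the same endpoints, and only finitely many components exceed any given diameter. So $\gamma_t$ is a Jordan curve in all cases.

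Approximate $\gamma_0$ by equipotentials inside $\Omega_0$, and $\gamma_1$ by equipotentials outside $\overline{\Omega_1}$. Their energies converge by Lemma~\ref{lem:approx}(i). Let $u_n$ be the harmonic function for the $n$th pair, extended by $0$ and $1$ to the sphere. By Beurling's estimate, the $u_n$ are equicontinuous on compact subsets of $\Chat\setminus C$. Every subsequential limit solves the Dirichlet problem defining $u$, so $u_n\to u$ locally uniformly off $C$, where $u$ is also extended by $0$ and $1$. By the first case and Lemma~\ref{lem:compact}, the curves $\{u_n=t\}$ converge along a subsequence to a Jordan curve. This curve is contained in $\gamma_t$, so it equals $\gamma_t$. Lower semicontinuity gives
\[
 I(\gamma_t)\le(1-t)I(\gamma_0)+tI(\gamma_1).
\]
The same inequality for the pairs $\gamma_a,\gamma_b$ with $0\le a<b\le1$ proves convexity. As $t\to0$, every subsequential limit of $\gamma_t$ is contained in $\gamma_0$, so $\gamma_t\to\gamma_0$. Lower semicontinuity and the last inequality give $I(\gamma_t)\to I(\gamma_0)$. The case $t\to1$ is symmetric.
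\end{proof}

\section{Harmonic paths and energy minimizers in isotopy classes}\label{sec:isotopy}

\subsection{Interpolating between analytic curves}

Fix three distinct points $p_1,p_2,p_3$. For a Jordan curve $\gamma$ through them, let $\gamma[j]$ be the closed arc of $\gamma$ that avoids $p_j$ and joins the other two points. The first step of the next proof borrows the idea of maximal isotopies from surface dynamics \cite{BCL}, in a setting where it is elementary.

\begin{prop}\label{prop:lens}
Let $\gamma_0,\gamma_1$ be analytic Jordan curves through $p_1,p_2,p_3$ that are isotopic relative to a finite set $F_0\supset\{p_1,p_2,p_3\}$. Then, for some $\ep>0$, they are the curves at times $0$ and $1$ of a harmonic path $(\gamma_t)_{-\ep<t<1+\ep}$ relative to $F_0$. Moreover, if $G$ is continuous and subharmonic on $\Chat\setminus\{p_j\}$, then
\begin{equation}\label{eq:barrier}
 \max_{\gamma_t[j]}G\le(1-t)\max_{\gamma_0[j]}G+t\max_{\gamma_1[j]}G,\qquad0\le t\le1.
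\end{equation}
\end{prop}

\begin{proof}
We may assume $\gamma_0\ne\gamma_1$. By analyticity, $\gamma_0\cap\gamma_1$ is then finite. Choose a maximal set $F$ with $F_0\subset F\subset F_0\cup(\gamma_0\cap\gamma_1)$ relative to which the curves are isotopic. Let $(\Psi_s)_{0\le s\le1}$ be an isotopy fixing $F$ with $\Psi_0=\id$ and $\Psi_1(\gamma_0)=\gamma_1$. Let $\pi:\ud\to\Chat\setminus F$ be the universal covering. Lift the isotopy starting from the identity, and call the final map $\widetilde\Psi$.

Each lift $\alpha$ of an arc of $\gamma_0\setminus F$ is a crosscut of $\ud$ that runs into two distinct cusps. The isotopy is uniformly continuous and fixes $F$, so $\alpha':=\widetilde\Psi(\alpha)$ runs into the same cusps.

\medskip\noindent\textit{Step 1: $\alpha$ and $\alpha'$ are disjoint.}
Suppose $\tilde q\in\alpha\cap\alpha'$, and let $q=\pi(\tilde q)\in(\gamma_0\cap\gamma_1)\setminus F$. Both $\tilde q$ and $\widetilde\Psi^{-1}(\tilde q)$ lie on $\alpha$. After precomposing $(\Psi_s)$ with an isotopy that preserves $\gamma_0$ and slides points along $\pi(\alpha)$, we may assume that $\widetilde\Psi(\tilde q)=\tilde q$. Then $s\mapsto\Psi_s(q)$ is a contractible loop in $\Chat\setminus F$.

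Evaluation at $q$ is a fibration from the group of orientation-preserving homeomorphisms fixing $F$ onto $\Chat\setminus F$ (see \cite[Sec.~4.2]{FM}). Lifting a contraction of the loop deforms the path $(\Psi_s)$, with fixed endpoints, into a path of homeomorphisms that also fix $q$. This contradicts the maximality of $F$.

Consequently $\alpha$ and $\alpha'$ bound a Jordan domain $L_\alpha\subset\ud$, which we call a \textit{lens}. Let $u_\alpha$ be the bounded harmonic function on $L_\alpha$ equal to $0$ on $\alpha$ and to $1$ on $\alpha'$.

\medskip\noindent\textit{Step 2: if $\alpha\neq\beta$ are lifts of arcs of $\gamma_0\setminus F$, then $u_\alpha\ne u_\beta$ at every point of $L_\alpha\cap L_\beta$.}
Closures and boundaries in this step are taken in $\ud$. The crosscuts $\alpha$ and $\beta$ are disjoint. Let $U$ be the component of $\ud\setminus\alpha$ containing $\beta$, and let $V$ be the component of $\ud\setminus\beta$ not containing $\alpha$. Put $U'=\widetilde\Psi(U)$ and $V'=\widetilde\Psi(V)$. Then
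\[
 \overline V\subset U,\qquad\overline{V'}\subset U'.
\]
The map $\widetilde\Psi$ preserves orientation and matches the ends of $\alpha$ with those of $\alpha'$. Hence $U$ and $U'$ abut the same arc of $\partial\ud$. By Step 1 they are nested, and $L_\alpha$ is the region between their boundaries. The same holds for $V$, $V'$, and $L_\beta$. There are four cases.
\begin{itemize}
\item If $U\subset U'$ and $V'\subset V$, then $L_\beta\subset V\subset U$, while $L_\alpha$ misses $U$. The lenses are disjoint.
\item If $U'\subset U$ and $V\subset V'$, then $L_\beta\subset V'\subset U'$, while $L_\alpha$ misses $U'$. The lenses are again disjoint.
\item Suppose $U\subset U'$ and $V\subset V'$. Then $\overline{L_\alpha}$ misses $U\supset\beta$, and $\overline{L_\beta}\subset\overline{V'}\subset U'$ misses $\alpha'$. So the boundary of $L_\alpha\cap L_\beta$ avoids $\beta\cup\alpha'$ and is contained in $\alpha\cup\beta'$. At its points on $\alpha$ we have $u_\alpha=0<u_\beta$. At its points on $\beta'$ we have $u_\alpha<1=u_\beta$. The functions are bounded, and the lenses accumulate at only finitely many points of $\partial\ud$. The maximum principle thus gives $u_\alpha<u_\beta$ on $L_\alpha\cap L_\beta$.
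\item The case $U'\subset U$, $V'\subset V$ follows from the previous one by exchanging $\gamma_0$ and $\gamma_1$.
\end{itemize}

\noindent\textit{Step 3: the motion.}
Let $\Sigma=\{0<\Re\tau<1\}$. For each arc $e$ of $\gamma_0\setminus F$, choose a lift $\alpha$ and a conformal map $\chi:\Sigma\to L_\alpha$ with $u_\alpha(\chi(\tau))=\Re\tau$. Put $\psi_e=\pi\circ\chi$. This map extends continuously to the closed strip, and sends the two sides homeomorphically onto $e$ and $\Psi_1(e)$. The ends of $L_\alpha$ run into the same cusps as $\alpha$ and $\alpha'$. Hence $\psi_e(\tau)$ tends to the endpoints of $e$ as $\Im\tau\to\pm\infty$, uniformly in $\Re\tau$.

Deck transformations commute with $\widetilde\Psi$, so they permute the lenses and the functions $u_\alpha$. Step 2 therefore shows that, for each $t\in(0,1)$,
\begin{equation}\label{eq:injective}
 (e,y)\mapsto\psi_e(t+iy)\quad\text{is injective and omits }F.
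\end{equation}
This also holds for $t=0$ and $t=1$, since $\gamma_0$ and $\gamma_1$ are simple. Thus
\[
 \gamma_t:=(F\cap\gamma_0)\cup\bigcup_e\psi_e(t+i\R)
\]
is a Jordan curve for $t\in[0,1]$, and it is the given curve when $t=0$ or $t=1$.

Let $\sigma$ be the anticonformal reflection in $\gamma_0$, defined on a $\sigma$-invariant neighborhood of $\gamma_0$ that avoids $F\setminus\gamma_0$. For small $\ep$, this neighborhood contains $\gamma_t$ for all $0\le t<\ep$. By Schwarz reflection, $\psi_e(\tau):=\sigma(\psi_e(-\bar\tau))$ continues $\psi_e$ holomorphically to $\Re\tau>-\ep$. Since $\sigma$ is injective and fixes $\gamma_0$, property \eqref{eq:injective} persists. We reflect in $\gamma_1$ in the same way. Now set
\[
 h_\tau|_F=\id,\qquad h_\tau\big(\psi_e(\tfrac12+iy)\big)=\psi_e(\tau+iy).
\]
By \eqref{eq:injective}, this is a holomorphic motion of $F\cup\gamma_{1/2}$ over $\{-\ep<\Re\tau<1+\ep\}$, and $h_\tau(\gamma_{1/2})$ depends only on $\Re\tau$. Theorem~\ref{thm:lambda} extends it to $\Chat$, which gives the harmonic path.

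Finally, if $e\subset\gamma_0[j]$, then $G\circ\psi_e$ is bounded and subharmonic on $\Sigma$, and $\Psi_1(e)\subset\gamma_1[j]$. The maximum principle for the strip gives \eqref{eq:barrier}.
\end{proof}

\subsection{General curves and constraints}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Choose $p_1,p_2,p_3\in P$ and finite sets $F_n$ as in Lemma~\ref{lem:countable}, all containing these three points. Let $P_n=F_n\cap\Gamma$. For $i=0,1$, Lemma~\ref{lem:approx}(ii) gives analytic curves $\gamma_i^n\to\gamma_i$, isotopic to $\Gamma$ relative to $F_n$, with $I(\gamma_i^n)\to I(\gamma_i)$. Let $(\gamma_t^n)$ be the harmonic path from Proposition~\ref{prop:lens} that joins them, and let $(h_\tau^n)$ be its motion, based at $1/2$. For $0<t<1$, Proposition~\ref{prop:three-lines}(ii) gives
\begin{equation}\label{eq:approx-ineq}
 I(\gamma_t^n)+\tfrac43\Big((1-t)\,d_{P_n}(\gamma_t^n,\gamma_0^n)^2+t\,d_{P_n}(\gamma_t^n,\gamma_1^n)^2\Big)\le(1-t)I(\gamma_0^n)+tI(\gamma_1^n).
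\end{equation}

For $\tau$ in a compact subset of $\Sigma$, the maps $h_\tau^n$ are uniformly quasiconformal and fix $p_1,p_2,p_3$. The trajectory of every other point omits these three values. So the maps $(\tau,z)\mapsto h^n_\tau(z)$ are locally equicontinuous. Along a subsequence, they converge locally uniformly on $\Sigma\times\Chat$ to a holomorphic motion $(h_\tau)$ of $\Chat$. This motion fixes every $F_n$, and hence fixes $E$.

By \eqref{eq:approx-ineq} and Lemma~\ref{lem:compact}, we may also assume that $\gamma_{1/2}^n$ converges to a Jordan curve $\gamma_{1/2}$. Then $h_\tau(\gamma_{1/2})=\lim_n\gamma^n_{\Re\tau}$ depends only on $\Re\tau$. This defines a harmonic path $(\gamma_t)_{0<t<1}$ relative to $E$. Each $\gamma_t^n$ is isotopic to $\Gamma$ relative to $F_n$, so $\gamma_t\in\X(E,\Gamma)$ by Lemma~\ref{lem:countable}. Lemma~\ref{lem:compact} and \eqref{eq:d-lsc} allow us to pass to the limit in \eqref{eq:approx-ineq}:
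\begin{equation}\label{eq:limit-ineq}
 I(\gamma_t)+\tfrac43\Big((1-t)\,d_P(\gamma_t,\gamma_0)^2+t\,d_P(\gamma_t,\gamma_1)^2\Big)\le(1-t)I(\gamma_0)+tI(\gamma_1).
\end{equation}
Since $(1-t)x^2+ty^2\ge t(1-t)(x+y)^2$, the triangle inequality gives \eqref{eq:main}. On $(0,1)$, the path is $d_P$-continuous by Theorem~\ref{thm:lambda}, and its energy is convex by Proposition~\ref{prop:three-lines}.

It remains to treat the endpoints. Let $G_j$ be the Green function of $\Chat\setminus\gamma_0[j]$ with pole at $p_j$, extended by $0$ to $\gamma_0[j]$. It is continuous and subharmonic away from $p_j$, and it vanishes only on $\gamma_0[j]$. Apply \eqref{eq:barrier} to $(\gamma_t^n)$ and let $n\to\infty$. Since $\gamma_i^n[j]\to\gamma_i[j]$ in the Hausdorff distance, we obtain
\[
 \gamma_t\subset\bigcup_{j=1}^3\Big\{G_j\le t\max_{\gamma_1[j]}G_j\Big\}.
\]
The curves $\gamma_t$ have bounded energy, so they are precompact by Lemma~\ref{lem:compact}. The last inclusion shows that each subsequential limit as $t\to0$ is contained in $\gamma_0$, and hence equals $\gamma_0$. By lower semicontinuity, $\liminf_{t\to0}I(\gamma_t)\ge I(\gamma_0)$. Together with \eqref{eq:limit-ineq}, this forces both $I(\gamma_t)\to I(\gamma_0)$ and $d_P(\gamma_t,\gamma_0)\to0$. The argument at $t=1$ is the same.
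\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:unique}]
The class $\X(E,\Gamma)$ is closed and its curves contain $P$, so Lemma~\ref{lem:compact} provides a minimizer $\gmin$. Let $\gamma\in\X(E,\Gamma)$ have finite energy, and apply Theorem~\ref{thm:main} with $\gamma_0=\gmin$ and $\gamma_1=\gamma$. Since $I(\gamma_t)\ge I(\gmin)$, inequality \eqref{eq:main} gives
\[
 I(\gamma)-I(\gmin)\ge\tfrac43(1-t)\,d_P(\gamma,\gmin)^2 .
\]
Letting $t\to0$ proves \eqref{eq:stability}, and with it uniqueness. If $\gamma\ne\gmin$, then $I(\gamma_t)<I(\gamma)$ for all $t<1$, while $d_P(\gamma_t,\gamma)\to0$ as $t\to1$. So $\gamma$ is not a local minimizer.

For chords, we may take $(D;a,b)=(\C\setminus[0,\infty);0,\infty)$. By \cite[Thm.~1.2]{Sung}, every isotopy class of chords through $\underline z$ contains a finite-energy chord $\eta$. Let $\Gamma=\eta\cup[0,\infty]$ and $E=P=\underline z\cup[0,\infty]$. Every curve in $\X(E,\Gamma)$ is the union of $[0,\infty]$ and a chord through $\underline z$, and the two energies agree by \eqref{eq:chord-loop}.

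Isotopies of chords extend to ambient isotopies that fix $\underline z$ and the boundary \cite[Lem.~4.1]{Sung}. Hence all chords in the class of $\eta$ arise in this way. Conversely, Theorem~\ref{thm:main} joins any finite-energy member of $\X(E,\Gamma)$ to $\Gamma$ by a $d_P$-continuous path. A quasiconformal map of $\Chat$ that fixes $P$ restricts to a self-map of $D$ that fixes $\underline z$ and all prime ends, and this map is uniformly close to the identity when its dilatation is small. By ($*$), the isotopy class of the chord is constant along the path. The two classes therefore have the same finite-energy members, and the statements about chords follow from \eqref{eq:stability}.
\end{proof}

\end{document}
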